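\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\js}{\langle s\rangle}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\ho}{\widehat{\omega}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

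\title{A rigidity theorem for global solutions of the 3D compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the compressible Euler equations in $\R^{1+3}$, with vorticity and entropy, for data equal to a state of rest outside a ball. We show that a solution which disturbs the gas outside this ball while it is still small, however weakly, breaks down in finite time. For data of any size, a global solution with bounded third derivatives in the wave zone never leaves the convex hull of its initial support. Flows confined in this way do exist. As a consequence, every profile other than a pure entropy perturbation leads to breakdown at small amplitude. This is the breakdown part of a conjecture of Klainerman, Wang, Yang and Yu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the compressible Euler equations in $\R^{1+3}_{t,x}$ for the pressure $p$, the velocity $v$ and the entropy $S$:
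\begin{equation}\label{euler}
D_tp+\rho c^2\dv v=0,\qquad \rho D_tv+\nabla p=0,\qquad D_tS=0,\qquad D_t=\partial_t+v\cdot\nabla.
\end{equation}
The gas is described by its internal energy $e(\tau,S)$, where $\tau=1/\rho$. We assume that $e$ is smooth and convex on a convex open subset of $(0,\infty)\times\R$, with $e_{\tau\tau}>0$. Then $p=-e_\tau$ and $c^2=\tau^2e_{\tau\tau}$. We fix a state of rest $(\bar p,0,\bar S)$, choose units in which $\rho=c=1$ there, and assume genuine nonlinearity at this state:
\begin{equation}\label{gn}
G:=1+\frac{\rho}{c}\,\frac{\partial c}{\partial\rho}\Big|_{S}\neq0.
\end{equation}
Polytropic gases qualify, with $G=(\gamma+1)/2$, and so do their isentropic flows. We write
\[U=(p-\bar p,\ v,\ S-\bar S),\qquad K(t)=\supp U(t,\cdot),\qquad B_R=\{|x|\le R\}.\]
By a \emph{solution} we mean a $C^\infty$ solution for which $K(t)$ is bounded, locally uniformly in $t$. It is \emph{global} if it exists for all $t\ge0$. Otherwise the maximal solution \emph{breaks down}.

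Our question is which solutions can be global. Sound waves tend to steepen and break, but a vortex need not emit any sound. We call a global solution \emph{silent} if the convex hull of $K(t)$ is nonincreasing in $t$. We show that, among solutions which remain small or merely uniformly smooth, only the silent ones are global. We also show that for small solutions any emission of sound forces breakdown in finite time. No sign condition, nondegeneracy condition or lower bound is imposed on the emitted wave.

\subsection{Compressible flows}
\subsubsection{Breakdown}
For irrotational isentropic flows, \eqref{euler} reduces to a quasilinear wave equation which violates the null condition. John \cite{John} proved blowup for model equations of this kind. Sideris \cite{Sid2} proved breakdown for \eqref{euler} when the data are compressed and outgoing, on average, near the edge of their support. The formation of shocks was described by Alinhac \cite{Ali}, Christodoulou \cite{Chr} and Christodoulou--Miao \cite{CM}. For flows with vorticity and entropy at the shock, see Luk--Speck \cite{LS} and Buckmaster--Shkoller--Vicol \cite{BSV}. The blowup theorems in these works assume compression or nondegeneracy of the data.

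The closest earlier result is due to Klainerman, Wang, Yang and P.~Yu \cite{KWYY}. For irrotational isentropic flows they fix any nonzero compactly supported profile and multiply it by a small $\eps$. They prove that a shock forms, at the time predicted by the linear radiation field. They conjecture an analogous statement for the full system. The recent preprint \cite{Pre} addresses the full system for data with a nontrivial pressure perturbation. We have not been able to consult its complete text.

The argument of \cite{KWYY} uses a linear sound wave that dominates the nonlinear errors. A vortex need not produce such a wave. Its sound is a nonlinear effect, and it can be much weaker than the flow or absent altogether.

\subsubsection{Silent flows}
\begin{exm}\label{gav}
Gavrilov \cite{Gav} constructed a nonzero $\mathbf u\in C_c^\infty(\R^3;\R^3)$ and a function $P\in C_c^\infty(\R^3)$ with $\mathbf u\cdot\nabla\mathbf u+\nabla P=0$, $\dv\mathbf u=0$ and $\mathbf u\cdot\nabla P=0$. For small $\eps$ put
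\[p=\bar p+\eps^2P,\qquad S=\bar S,\qquad v=\eps\rho^{-1/2}\mathbf u.\]
Since $\rho$ is a function of $P$, this is a steady solution of \eqref{euler}. See Fanelli--Feireisl \cite{FF} for related constructions. The states $(\bar p,0,S(x))$ are steady too.
\end{exm}

Thus there are arbitrarily small nontrivial global solutions, and a general breakdown theorem has to account for them.

\subsection{Unique continuation}
To separate silent flows from all others, we must know that a wave which leaves the vortex cannot fade away without reaching infinity. For the linear wave equation this follows from Holmgren's theorem. That theorem fails for nonlinear systems \cite{Met}, and for wave operators with smooth lower order terms \cite{AB}. In particular, we cannot assume that the edge of a disturbance moves at the speed of sound.

We use unique continuation from null infinity instead; see \cite{IK,AS,ASS} for background. D.~Yu \cite{Yu} considered semilinear systems with the null condition. He proved that the data outside a ball and the radiation field outside a cone determine the solution outside a hyperboloid. We apply the linear theorem behind his result in the opposite regime, where the null condition fails. In that regime the vanishing of the radiation field need not be assumed, because it follows from global existence.

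\subsection{The main theorems}

\begin{thm}\label{thm1}
For every $R>0$ there is $\eps_0>0$, depending only on $R$ and the gas, with the following property. Let $U$ be a global solution of \eqref{euler} with $K(0)\subset B_R$. Suppose that $T\ge0$ and
\[\norm{U(t)}_{H^{11}}\le\eps_0\qquad\text{for }0\le t\le T.\]
Then $K(t)\subset B_R$ for $0\le t\le T+3R$.
\end{thm}

Equivalently, a solution breaks down in finite time if $U(t,x)\ne0$ at a single point outside $B_R$ while $U$ is still small. For data of size $\eps$, this covers a time interval of length $\gtrsim1/\eps$. The second theorem has no smallness assumption.

\begin{thm}\label{thm2}
A global solution of \eqref{euler} is silent if and only if $\nabla^3U$ is bounded in the wave zone $\{|x|\ge t/2\}$. Moreover, if a global solution is not silent, then for every integer $j\ge27$ and all sufficiently large $t$,
\begin{equation}\label{growth}
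\norm{\nabla^jU(t)}_{L^\infty(|x|\ge t/2)}\ge t^{j-27}.
\end{equation}
\end{thm}

Theorem \ref{thm1} yields breakdown criteria that involve only the initial data.

\begin{cor}\label{cor1}
For every $R>0$ there are $\eps_*,C>0$ such that the following holds. If $U$ is a global solution with $K(0)\subset B_R$ and $\eps:=\norm{U(0)}_{H^{11}}\le\eps_*$, then at $t=0$
\begin{equation}\label{incomp}
\norm{p-\bar p}_{H^1}+\norm{\dv v}_{L^2}\le C\eps\norm{\curl v}_{L^2}.
\end{equation}
In particular, all small curl-free data with $(p,v)\not\equiv(\bar p,0)$ lead to breakdown, whatever their entropy.
\end{cor}

\begin{cor}\label{cor2}
Let $U_1=(p_1,v_1,S_1)\in C_c^\infty(\R^3)$ with $(p_1,v_1)\not\equiv0$. For all sufficiently small $\eps>0$, the solution with data $\eps U_1$ breaks down in finite time.
\end{cor}

\begin{rmk}
Example \ref{gav} shows that the silent alternative cannot be removed from either theorem, and that the power of $\eps$ in \eqref{incomp} is optimal. It also shows that the threshold in Corollary \ref{cor2} cannot be uniform over bounded families of profiles. The thresholds in Theorem \ref{thm1} and Corollary \ref{cor1} are uniform.
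\end{rmk}

\begin{rmk}
Corollary \ref{cor2} is the breakdown part of the conjecture in \cite{KWYY} for the full system. The excluded profiles give steady states. The irrotational isentropic case is due to \cite{KWYY}, and we claim no priority over \cite{Pre} when $p_1\not\equiv0$. The corollary includes pure vortex data, with $p_1=0$ and $\dv v_1=0$, whose linear radiation field vanishes.
\end{rmk}

\begin{rmk}
Two questions remain open here. First, we do not identify the first singularity or bound its time. The vortex could become singular before the emitted wave breaks. Second, we do not exclude global solutions with the growth \eqref{growth}. So for large solutions, and for sound first emitted after a small solution has become large, we obtain only loss of regularity in finite or infinite time.
\end{rmk}

\subsection{Idea of the proofs}
A thin layer behind the outer sound cone soon consists of gas that was initially at rest. In this layer the flow has a potential $\phi$. The function $w=r\phi$ solves the Burgers-type equation $w_{sq}+Gw_qw_{qq}=0$, with $s\approx\log t$ and $q=r-t$, up to terms with a factor $1/t$. We have no lower bound for $w$ and no information on its sign. We must therefore control the layer for arbitrarily long times, and arbitrarily close to a shock.

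In Section \ref{s3} we do this with the contact transformation that solves the Burgers equation. It turns the full equation into one scalar equation that stays regular at a shock and has energy estimates without loss of derivatives. A transformation of this type was used for the dispersionless KP equation by Manakov--Santini \cite{MS} and Grava--Klein--Eggers \cite{GKE}. It is related to Alinhac's blowup system \cite{Ali}. The coercive spacetime term in our estimate is a version of the one in \cite{Ali,Chr}. We use no estimate from those works.

In Section \ref{s4} we show that a global solution has a radiation field in the new coordinates. Absence of shocks forces it to be a pure rarefaction. A nonzero rarefaction would carry kinetic energy of order $\log t$, so the radiation field vanishes. The theorem of \cite{Yu} then shows that the outer part of the layer is eventually empty.

In Section \ref{s5} we carry this information back to finite times. As in \cite{Yu}, we sweep with pseudoconvex surfaces. Our surfaces always move outward relative to the gas at rest, so the gas next to a point of contact carries no vorticity. This is what lets the argument treat the full system.

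\section{Preliminaries}

\subsection{Notations}
Unless stated otherwise, constants depend only on the gas. We write $r=|x|$, $\omega=x/r$, $\ho=(-1,\omega)$ and $\Box=-\partial_t^2+\Delta$. The symbol $\nabla$ denotes spatial derivatives, and $\partial$ denotes spacetime derivatives. The rotation fields are $\Omega_1,\Omega_2,\Omega_3$, so that $\Delta_\omega=\sum\Omega_k^2$. Repeated indices are summed.

\subsection{Standard facts}
The system \eqref{euler} is symmetric hyperbolic and invariant under $(t,x)\mapsto(\lambda t,\lambda x)$. We refer to \cite{Maj} for the local theory. By finite speed of propagation \cite{Sid1},
\begin{equation}\label{fsp}
K(t)\subset K(t')+B_{t-t'},\qquad t'\le t.
\end{equation}

Let $\W_t=\{|x|\ge a(t)\}$ with $a\ge1$. Suppose that for $t_1\le t\le t_2$ the quantity $|U|$ is below a fixed small constant on $\W_t$, and that $|v|+c\le a'(t)$ on $\partial\W_t$. Then for $j\ge3$ and $t_1\le t\le t_2$,
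\begin{equation}\label{tame}
\norm{U(t)}_{H^j(\W_t)}\le C_j\exp\Big(C_j\int_{t_1}^t\norm{U(t')}_{W^{1,\infty}(\W_{t'})}dt'\Big)\norm{U(t_1)}_{H^j(\W_{t_1})}.
\end{equation}
This is the usual energy estimate, in which the boundary flux has a favourable sign. The Sobolev and Moser inequalities on $\W_t$ follow by extension to $\R^3$, with constants independent of $a(t)\ge1$. The same estimate holds with $\W_t=\R^3$.

Finally, the integral of
\[\rho\big[\tfrac12|v|^2+e(\tau,S)-e(1,\bar S)+\bar p(\tau-1)-e_S(1,\bar S)(S-\bar S)\big]\]
is conserved. Since $e$ is convex, every global solution satisfies
\begin{equation}\label{kin}
\sup_{t\ge0}\int\rho|v|^2\,dx<\infty.
\end{equation}

\subsection{The potential equation}
Let $h=\int_{\bar p}^p\rho(p',\bar S)^{-1}dp'$. In a region where $S=\bar S$ and $\curl v=0$, the form $v\cdot dx-(\frac12|v|^2+h)\,dt$ is closed. If it equals $d\phi$, then $h=-\phi_t-\frac12|\nabla\phi|^2$, and the equation $D_th+c^2\dv v=0$ reads
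\begin{equation}\label{pot}
\Box\phi+H^{\alpha\beta}(\partial\phi)\partial_\alpha\partial_\beta\phi=0,
\end{equation}
where $H^{00}=0$, $H^{0i}=H^{i0}=-\partial_i\phi$ and $H^{ij}=(c^2-1)\delta^{ij}-\partial_i\phi\,\partial_j\phi$. At $h=0$ we have $dc^2/dh=2(G-1)$. Hence
\begin{equation}\label{nonnull}
H(0)=0,\qquad H^{\alpha\beta}(\lambda\ho)\,\ho_\alpha\ho_\beta=2G\lambda+O(\lambda^2).
\end{equation}
Where $\partial\phi$ is small, we can also write \eqref{pot} as a linear equation with smooth coefficients:
\begin{equation}\label{lin}
\Box\phi+V^\alpha\partial_\alpha\phi=0,\qquad |V|\lesssim|\partial^2\phi|.
\end{equation}

\subsection{The unique continuation property}
We use two known uniqueness theorems. The first is a special case of H\"ormander's theorem \cite[Theorem 28.3.4]{Hor}. Its hypothesis on $f$ implies strong pseudoconvexity, at characteristic points as well.

\begin{prop}[H\"ormander]\label{horm}
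Let $f$ be smooth near $P\in\R^{1+3}$, with $df(P)\ne0$. Suppose that the Hessian of $f$ at $P$ is positive on every nonzero Minkowski null vector. If $\phi$ and $V$ are smooth, $\Box\phi+V^\alpha\partial_\alpha\phi=0$ near $P$, and $\phi=0$ where $f>f(P)$, then $\phi=0$ near $P$.
\end{prop}

The second is a special case of \cite[Theorem 2]{Yu}.

\begin{prop}[D.~Yu]\label{yu}
Let $R_1>|R_2|$ and $\mathcal D=\{t>0,\ r^2-(t+R_2)^2>R_1^2-R_2^2\}$. Let $\phi\in C^2(\mathcal D)$ solve $\Box\phi+V^\alpha\partial_\alpha\phi=0$ with $V$ continuous, and let $\phi=0$ for $r-t\ge R_1$. Suppose that for some $0<\gamma\le1$, $\gamma'>0$ and some constant $C$, we have in $\mathcal D$
\[|V|\le\frac{C}{(1+t+r)^{1+\gamma}},\qquad |\phi|+|\partial\phi|+(1+t+r)|(\partial_t+\partial_r)\phi|\le\frac{C}{(1+t+r)^{3/2+\gamma'}}.\]
Then $\phi=0$ in $\mathcal D$.
\end{prop}

Proposition \ref{horm} gives a maximum principle for the support of a general flow.

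\begin{lem}\label{maxp}
Let $U$ be a global solution and $f=|x-x_0|^2-b(t)$. Assume that $b$ is smooth, with $b'>0$ and $b''<2$ on $[t_1,\infty)$. If $\sup_{K(t)}f(t,\cdot)\to-\infty$ as $t\to\infty$, then
\[\sup_{K(t)}f(t,\cdot)\le\sup_{K(t_1)}f(t_1,\cdot)\qquad\text{for all }t\ge t_1.\]
\end{lem}
\begin{proof}
Let $\mathcal K$ be the closure of $\{t\ge t_1,\ U\ne0\}$, which we may assume is nonempty. By \eqref{fsp}, its slice at $t_1$ is $K(t_1)$. The function $f$ attains its maximum over $\mathcal K$ at some point $P$. Suppose that $P$ lies in $\{t>t_1\}$.

Near $P$ we have $U=0$ where $f>f(P)$. Hence $U(P)=0$ and $D_tf(P)=-b'<0$. A neighbourhood of $P$ is therefore filled by arcs of particle paths, each of which meets $\{f>f(P)\}$. It follows that $S=\bar S$ in this neighbourhood. The vorticity then solves a linear homogeneous ODE along each arc, so it vanishes too.

Thus there is a potential $\phi$ near $P$, which we may take to vanish where $f>f(P)$. It solves \eqref{lin}. On a null vector $(1,\theta)$, $|\theta|=1$, the Hessian of $f$ equals $2-b''>0$. Proposition \ref{horm} gives $U=0$ near $P$, which contradicts $P\in\mathcal K$.
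\end{proof}

Let $R(t)$ be the smallest $R\ge0$ with $K(t)\subset B_R$. By \eqref{fsp}, $R(t)-t$ decreases to a limit $q_*\in[-\infty,\infty)$.

\begin{lem}\label{front}
Let $U$ be a global solution and $0\le t_1<t_2$.
\begin{enumerate}[\rm(i)]
\item If $K(t_1)\subset x_0+B_R$, and $K(t)\subset x_0+B_{t-t_2}$ for all large $t$, then $K(t)\subset x_0+B_R$ for $t_1\le t\le t_2$.
\item If $q_*=-\infty$, then $U$ is silent.
\item If $q_*>-\infty$, there is $M>0$, depending on $U$, such that $R(t)\le t+q_*+M/t$ for large $t$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Fix $t_3\in(t_1,t_2)$ and $\eta>0$. Choose a smooth $b$ with
\[b(t)=\eta(t-t_1)\ \text{ on }[t_1,t_3],\qquad 0\le b''<2,\qquad \int_{t_3}^\infty(2-b'')\,dt<2(t_2-t_3).\]
Then $b'(t)\ge2(t-t_2)+\eta$ for $t\ge t_3$, so $(t-t_2)^2-b(t)\to-\infty$. By Lemma \ref{maxp}, $|x-x_0|^2\le R^2+\eta(t-t_1)$ on $K(t)$ for $t_1\le t\le t_3$. Now let $\eta\to0$ and $t_3\to t_2$, and use the continuity of $U$.

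(ii) Part (i) applies to every ball containing $K(t_1)$ and every $t_2$. The intersection of these balls is the convex hull of $K(t_1)$.

(iii) Take $t_1=|q_*|+1$, $x_0=0$ and $b=(t+q_1)^2-e^{-t}$, where $q_1>q_*$. Lemma \ref{maxp} gives $R(t)^2\le(t+q_1)^2+R(t_1)^2+1$ for $t\ge t_1$. Let $q_1\to q_*$.
\end{proof}

\section{The energy estimates}\label{s3}

In this section $\phi$ is a solution of \eqref{pot} which vanishes for $r\ge t$. Fix $t_0\ge1$. For $t\ge t_0$ set
\[s=\log(t/t_0),\qquad q=r-t,\qquad \kappa=1/t,\qquad \js=1+s,\qquad\beta=e^{-s/4}.\]
We regard $w=r\phi$ as a function of $(s,q,\omega)$ and define
\begin{equation}\label{contact}
u=Gsw_q-q,\qquad \psi=w-\tfrac12Gsw_q^2.
\end{equation}

\begin{defn}
A \emph{regular layer of length $\sigma\ge0$} is a set
\[\{0\le s\le\sigma,\ q\ge q_-(s,\omega)\}\subset\{r>0\},\]
with $q_-<0$ continuous, near which $\phi$ is a smooth solution of \eqref{pot}, on which $\partial_qu<0$, and such that $u=1+\beta$ at $q=q_-$.
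\end{defn}

On a regular layer $(s,u,\omega)$ are coordinates, and $\psi=0$ for $u\le0$. The part $q\le0$ of the layer becomes
\[\M_\sigma=\{0\le s\le\sigma,\ 0\le u\le1+\beta(s)\}\times\Sph.\]
Derivatives of $\psi$ always refer to these coordinates. Let $Y_0=\partial_s$ and $Y_k=\Omega_k$ for $k=1,2,3$, taken at fixed $u$. Let $Z$ be any of $\partial_u,Y_0,\dots,Y_3$, and let $Z^I$ be a product of $|I|$ such fields.

\begin{prop}\label{apriori}
There are constants $\eps\in(0,1)$, $T_0$ and $C$ with the following property. Suppose that $t_0\ge T_0$, and that on a regular layer of length $\sigma$
\begin{equation}\label{boot}
|Z^I\psi|\le\eps\js\qquad\text{for }|I|\le6.
\end{equation}
Let $\eps_1=\max_{|I|\le9}\sup_{s=0}|Z^I\psi|$. Then on this layer
\begin{equation}\label{improve}
|Z^I\psi|\le C(\eps_1+t_0^{-3/16})\js^{1/2}\qquad\text{for }|I|\le6.
\end{equation}
\end{prop}

The constants are independent of $\sigma$ and of the size of $w_{qq}$. In particular, the estimate does not degenerate near a shock.

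We derive the equation for $\psi$ in Section \ref{s31}. We then apply one multiplier to all its derivatives, treating the boundary terms in Section \ref{s32} and the bulk terms in Section \ref{s33}. Throughout we assume \eqref{boot}, and we write $O_*(\kappa^\lambda)$ for a quantity bounded by $C\js^C\kappa^\lambda$. Since $\kappa=e^{-s}/t_0$, for $\lambda>0$ such a quantity and its integral in $s$ are $O(t_0^{-\lambda})$. We fix $\eps$ first and then take $T_0$ large.

\subsection{Setup}\label{s31}
Let $\tY_k$ denote the fields $\partial_s,\Omega_1,\Omega_2,\Omega_3$ taken at fixed $q$. Call an expression \emph{admissible} if it is a polynomial in $s,q,w,w_q,\tY_kw$ whose coefficients are smooth functions of $\omega$ and of $\kappa,\kappa q,\kappa w,\kappa w_q,\kappa\tY_kw$. The latter quantities will be small. We write $\fa$ for any admissible expression.

We have $\partial_t=\kappa\tY_0-\partial_q$ and $r^{-1}=\kappa(1+\kappa q)^{-1}$. Also, $r(\partial_i-\omega_i\partial_q)$ is a combination of rotations with coefficients depending on $\omega$. Therefore
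\begin{align*}
r\Box\phi&=2\kappa w_{sq}-\kappa^2(w_{ss}-w_s)+r^{-2}\Delta_\omega w,\\
\partial_\alpha\phi&=\kappa\ho_\alpha w_q+\kappa^2\fa,\\
r\partial_\alpha\partial_\beta\phi&=\ho_\alpha\ho_\beta w_{qq}+\kappa\textstyle\sum\fa\,\tY_kw_q+\kappa^2\sum\fa\,\tY_k\tY_lw+\kappa\fa.
\end{align*}
By \eqref{nonnull} and Taylor's formula, $H^{\alpha\beta}=\kappa\fa$ and $H^{\alpha\beta}\ho_\alpha\ho_\beta=2G\kappa w_q+\kappa^2\fa$. Multiplying \eqref{pot} by $r/\kappa$, we obtain
\begin{equation}\label{weq}
2w_{sq}+2Gw_qw_{qq}+\kappa\big(a^{kl}\tY_k\tY_lw+a^k\tY_kw_q+aw_{qq}+a_*\big)=0.
\end{equation}
Here $a^k,a,a_*$ are admissible, and $(a^{kl})$ is symmetric and equals $\operatorname{diag}(-1,1,1,1)+\kappa\fa$.

Next we change variables. By \eqref{contact},
\[d\psi=(w_s+\tfrac12Gw_q^2)\,ds-w_q\,du+d_\omega w,\]
where $d_\omega$ is the angular part of the differential at fixed $(s,q)$. Hence
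\begin{equation}\label{inv}
q=-u-Gs\psi_u,\quad w=\psi+\tfrac12Gs\psi_u^2,\quad w_q=-\psi_u,\quad \tY_kw=W_k:=Y_k\psi-\tfrac12G\delta_{k0}\psi_u^2.
\end{equation}
The Jacobian of the change of variables is
\begin{equation}\label{mu}
\mu:=-\frac{\partial q}{\partial u}=1+Gs\psi_{uu}=\frac1{1-Gsw_{qq}}>0.
\end{equation}
We have $\partial_q=-\mu^{-1}\partial_u$ and $\tY_k=Y_k+\mu^{-1}(Y_kq)\partial_u$, so that
\begin{equation}\label{second}
\mu w_{qq}=\psi_{uu},\qquad \mu\tY_kw_q=-\partial_uW_k,\qquad \mu\tY_k\tY_lw=\mu Y_kW_l+(Y_kq)\,\partial_uW_l.
\end{equation}
In particular $\mu(w_{sq}+Gw_qw_{qq})=-\psi_{su}$. After multiplication by $\mu$, equation \eqref{weq} becomes
\begin{equation}\label{psieq}
2\psi_{su}=\kappa\N,\qquad \N=a^{kl}\big(\mu Y_kW_l+(Y_kq)\,\partial_uW_l\big)-a^k\partial_uW_k+a\psi_{uu}+\mu a_*.
\end{equation}

No negative power of $\mu$ appears in \eqref{psieq}. By \eqref{boot} and \eqref{inv}, the quantities $q,w,w_q,\tY_kw$ are $O_*(1)$. So $\N$ is a smooth function of $(s,u,\omega)$ and of $Z^I\psi$, $|I|\le2$, and each of its partial derivatives is $O_*(1)$. Second derivatives of $\psi$ that contain no $\partial_u$ occur only in the term $\mu a^{kl}Y_kY_l\psi$.

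Let $\ell^k$ and $\ell$ be the partial derivatives of $\N$ with respect to $Y_k\psi_u$ and $\psi_{uu}$. Define a symmetric contravariant tensor $\A$ by
\begin{equation}\label{Adef}
\A(dz,dz)=-2z_sz_u+\kappa\mu a^{kl}Y_kz\,Y_lz+\kappa z_u(\ell^kY_kz+\ell z_u).
\end{equation}
Divergences are taken with respect to $ds\,du\,d\omega$. All the fields $Z$ are divergence free.

\begin{lem}\label{comm}
For $z=Z^I\psi$ with $|I|\le8$, we have
\[|\dv(\A\,dz)|\le O_*(\kappa)\Big(1+\sum_{|J|\le8}|ZZ^J\psi|\Big).\]
\end{lem}
\begin{proof}
For $|I|=0$ this follows from \eqref{boot} and \eqref{psieq}. Otherwise apply $Z^I$ to \eqref{psieq}. Up to commutators of rotations, the terms of order $|I|+2$ are
\[-2z_{su}+\kappa\mu a^{kl}Y_kY_lz+\kappa\ell^kY_kz_u+\kappa\ell z_{uu}.\]
This expression differs from $\dv(\A\,dz)$ by $O_*(\kappa)|Zz|$, since the coefficients involve only two derivatives of $\psi$. Each remaining term is $O_*(\kappa)$ times a product of derivatives of $\psi$ of order at most $9$. Two factors of order at least $7$ would require $|I|\ge10$. So all factors but at most one are controlled by \eqref{boot}.
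\end{proof}

\subsection{The boundary terms}\label{s32}
Let
\[\theta=e^{-u}du+\beta\,ds,\qquad n=d(u-1-\beta)=du+\tfrac14\beta\,ds.\]
The covector $n$ is the outward conormal of the side $u=1+\beta$ of $\M_\sigma$. Note that $\kappa^{1/4}\le\beta\le1$.

\begin{lem}\label{lor}
The tensor $\A$ has signature $(-,+,+,+)$. The covectors $ds$, $\theta$ and $n$ are timelike and lie in the same cone.
\end{lem}
\begin{proof}
Let $\zeta=\lambda_1du+\lambda_2ds$, with $\lambda_1\ge0$, $\lambda_2>0$ and $\lambda_2\ge\beta\lambda_1/4$. Then $\lambda_1\le4\kappa^{-1/4}\lambda_2$, so
\[\A(\zeta,\zeta)\le-2\lambda_1\lambda_2-\tfrac12\kappa\mu\lambda_2^2+O_*(\kappa)\lambda_1(\lambda_1+\lambda_2)<0.\]
These $\zeta$ form a convex set containing $ds$, $\theta$ and $n$.

It remains to find a three dimensional subspace on which $\A$ is positive. Write $\zeta_u=\zeta(\partial_u)$, $\zeta_k=\zeta(Y_k)$ and $\zeta'=(\zeta_1,\zeta_2,\zeta_3)$. Consider the subspace
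\[-2\zeta_0+\kappa(\ell^k\zeta_k+\ell\zeta_u)=2\zeta_u.\]
On it we have $|\zeta_0|\le2|\zeta_u|+O_*(\kappa)|\zeta'|$, and hence
\[\A(\zeta,\zeta)=2\zeta_u^2+\kappa\mu a^{kl}\zeta_k\zeta_l\ge2\zeta_u^2+\kappa\mu\big(\tfrac12|\zeta'|^2-C\zeta_u^2\big).\]
This is positive definite because $0<\kappa\mu=O_*(\kappa)$.
\end{proof}

Our multiplier and its current are
\[X=-\A\theta,\qquad J=-(Xz)\,\A\,dz+\tfrac12\A(dz,dz)X.\]
For a covector $\zeta$ we have $\zeta(J)=\A(\theta,dz)\A(\zeta,dz)-\frac12\A(\theta,\zeta)\A(dz,dz)$. This is the energy-momentum tensor of $z$ evaluated on $(\theta,\zeta)$. By Lemma \ref{lor}, it is nonnegative for $\zeta=ds$ and for $\zeta=n$. A direct computation gives
\[\dv J=-(Xz)\dv(\A\,dz)-B[X,\A],\qquad B[X,\A]:=-\tfrac12\big(\mathcal L_X\A+(\dv X)\A\big)(dz,dz),\]
where $\mathcal L_X$ is the Lie derivative. For $z=Z^I\psi$ with $|I|\le8$, there is no flux through $u=0$. The divergence theorem yields
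\begin{equation}\label{id}
\int_{\M_\sigma}B[X,\A]\le C\eps_1^2+\int_{\M_\sigma}|Xz|\,|\dv(\A\,dz)|.
\end{equation}

\subsection{The bulk terms}\label{s33}
Set
\[Q[z]=z_s^2+\beta z_u^2+\frac{\kappa}{\js}|\Omega z|^2.\]
The weight of the angular term contains no factor $\mu$. We have
\begin{equation}\label{Qctl}
|z_s|+|z_u|\lesssim\kappa^{-1/8}Q[z]^{1/2},\qquad |Zz|\lesssim\js^{1/2}\kappa^{-1/2}Q[z]^{1/2}.
\end{equation}

\begin{lem}\label{bulk}
If $\eps$ is small and $T_0$ is large, then $B[X,\A]\gtrsim Q[z]$.
\end{lem}
\begin{proof}
Split $\A=\A_0+\A_1+\A_2+\A_3$, where
\[\A_0(dz,dz)=-2z_sz_u,\qquad \A_1(dz,dz)=\kappa\mu(|\Omega z|^2-z_s^2),\]
$\A_2$ is the last term of \eqref{Adef}, and $\A_3=O_*(\kappa^2)$. Split $X=X_0+X_1$, where $X_0=e^{-u}\partial_s+\beta\partial_u$ and $X_1=O_*(\kappa)$. The first derivatives of the coefficients of $\A_3$ and $X_1$ obey the same bounds. We have
\[\dv X_0=0,\qquad [X_0,\partial_s]=\tfrac14\beta\partial_u,\qquad [X_0,\partial_u]=e^{-u}\partial_s,\qquad [X_0,\Omega_k]=0.\]
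It follows that
\begin{align*}
B[X_0,\A_0]&=e^{-u}z_s^2+\tfrac14\beta z_u^2,\\
B[X_0,\A_1]&=-\tfrac12X_0(\kappa\mu)|\Omega z|^2+O_*(\kappa)|z_s||Zz|.
\end{align*}
Every term of $B[X_0,\A_2]$ and of $B[X_1,\A_0]$ has a coefficient $O_*(\kappa)$ and a factor $z_s$ or $z_u$. All other contributions are $O_*(\kappa^2)|Zz|^2$. By \eqref{Qctl},
\begin{equation}\label{Bmain}
B[X,\A]=e^{-u}z_s^2+\tfrac14\beta z_u^2-\tfrac12X_0(\kappa\mu)|\Omega z|^2+O_*(\kappa^{3/8})Q[z].
\end{equation}

It remains to bound
\[-X_0(\kappa\mu)=\kappa\big[e^{-u}(\mu-\mu_s)-\beta\mu_u\big]\]
from below. Differentiating \eqref{psieq} in $u$ gives $\psi_{suu}=O_*(\kappa)$. Thus
\[\mu-\mu_s=1+(s-1)G\psi_{uu}+O_*(\kappa).\]
For $s\le1$ we have $1+(s-1)G\psi_{uu}\ge1-2|G|\eps\ge\frac12$. For $s\ge1$ we use \eqref{mu}:
\[1+(s-1)G\psi_{uu}=\frac1s+\frac{s-1}{s}\,\mu\ge\frac1s.\]
Finally, $|\beta\mu_u|=\beta s|G\psi_{uuu}|\le|G|\eps\beta\js^2\lesssim\eps/\js$. Since $0\le u\le2$, we conclude that $-X_0(\kappa\mu)\gtrsim\kappa/\js$ for small $\eps$ and large $T_0$. The lemma now follows from \eqref{Bmain}.
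\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
Let $\mathcal Q=\sum_{|I|\le8}Q[Z^I\psi]$. By \eqref{Qctl} and Lemma \ref{comm}, for $z=Z^I\psi$ with $|I|\le8$,
\[|Xz|\lesssim\kappa^{-1/8}\mathcal Q^{1/2},\qquad |\dv(\A\,dz)|\le O_*(\kappa^{1/2})(1+\mathcal Q^{1/2}).\]
Sum \eqref{id} over $I$ and use Lemma \ref{bulk} to get
\[\int_{\M_\sigma}\mathcal Q\lesssim\eps_1^2+\int_{\M_\sigma}O_*(\kappa^{3/8})(1+\mathcal Q).\]
The integrals are finite because $\M_\sigma$ is compact. For large $T_0$ we absorb the last term and obtain
\[\sum_{|I|\le8}\int_{\M_\sigma}|\partial_sZ^I\psi|^2\le\int_{\M_\sigma}\mathcal Q\lesssim\eps_1^2+t_0^{-3/8}.\]
Since $\beta$ is decreasing, we can integrate in $s$ from $0$ at fixed $(u,\omega)$ without leaving $\M_\sigma$. This gives
\[\norm{Z^I\psi(s)}_{L^2([0,1+\beta(s)]\times\Sph)}\lesssim(\eps_1+t_0^{-3/16})\js^{1/2},\qquad|I|\le8.\]
The embedding $H^2\subset L^\infty$ on these three dimensional slices proves \eqref{improve}. \qed

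\section{Application of the energy estimates}\label{s4}

We now show that a global solution must withdraw from any outer layer in which it is small. Nothing is assumed about its size behind the layer.

\begin{prop}\label{layer}
There is $\varrho_0$, depending only on the gas, with the following property. Let $U$ be a global solution, $t_*\ge0$ and $\varrho\ge\varrho_0$. Suppose that
\[K(t_*)\subset B_\varrho,\qquad \norm{U(t_*)}_{H^{11}(|x|\ge\varrho-10)}\le\varrho^{-12}.\]
Then $K(t)\subset B_{\varrho+t-t_*-1/2}$ for all sufficiently large $t$.
\end{prop}

\subsection{Setup}
Translate time so that $t_*=\varrho$, and set $t_0=\varrho+3$. By \eqref{fsp}, $U=0$ for $r\ge t\ge\varrho$. Apply \eqref{tame} with $a(t)=\varrho-10+2(t-\varrho)$, together with the usual continuity argument. For large $\varrho_0$ this gives
\begin{equation}\label{small0}
\norm{U(t)}_{H^{11}(|x|\ge\varrho-4)}\lesssim\varrho^{-12},\qquad\varrho\le t\le t_0.
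\end{equation}

Let $\OO$ be the union of the particle paths issuing from $\{t=\varrho,\ r>\varrho\}$. This set is relatively open in $\{t\ge\varrho\}$, is simply connected, and contains $\{r>t\ge\varrho\}$. In $\OO$ we have $S=\bar S$ and $\curl v=0$. So there is a potential $\phi$ on $\OO$ which solves \eqref{pot} and vanishes for $r\ge t$.

By \eqref{small0}, a particle with $r\ge\varrho+\frac12$ at time $t_0$ has moved by $O(\varrho^{-12})$ since time $\varrho$. Hence $\OO$ contains $\{t=t_0,\ q\ge-\frac52\}$. On this set, \eqref{small0} and \eqref{euler} give $|\partial^\alpha\phi|\lesssim\varrho^{-12}$ for $|\alpha|\le10$. Each field $\tY_k$ costs a factor $O(\varrho)$. So $w=r\phi$ and its derivatives of order at most $10$ with respect to $\partial_q,\tY_k$ are $O(\varrho^{-1})$.

At $s=0$ we have $u=-q$ and $\mu=1$. There $Z^I\psi$, for $|I|\le9$, is a polynomial without constant term in these derivatives of $w$. Thus $\{s=0,\ q\ge-2\}$ is a regular layer of length $0$, with $\eps_1\lesssim\varrho^{-1}$. We fix $\varrho_0\ge T_0$ so large that the right side of \eqref{improve} is at most $\frac12\eps\js$.

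\subsection{The radiation field}

\begin{lem}\label{cont}
For every $\sigma\ge0$, the set $\OO$ contains a regular layer of length $\sigma$ on which \eqref{boot} holds.
\end{lem}
\begin{proof}
Regular layers of different lengths are nested, since $q_-(s,\omega)$ is the largest $q$ at which $u=1+\beta$. So the set of $\sigma$ with the stated property is an interval containing $0$. It is open in $[0,\infty)$, by Proposition \ref{apriori} and the implicit function theorem.

Suppose that it contains $[0,\sigma)$ with $0<\sigma<\infty$. By \eqref{inv} and \eqref{boot}, the function $q_-$ and its first derivatives are $O_*(1)$. So $q_-$ extends to $s=\sigma$ as a Lipschitz function, and $r\ge t/2$ on the closed layer.

Let $P$ be a point with $s=\sigma$ and $q\ge q_-$. We claim that $P\in\OO$. By continuity, $v(P)=O_*(\kappa)$. Along the particle path through $P$, near $P$, the function $q=r-t$ therefore decreases at a rate at least $\frac12$. On the other hand, $q_-$ changes at a rate $O_*(\kappa)$, since $s$ and $\omega$ change at a rate $O(\kappa)$. Hence just before reaching $P$ the path lies in $\{q>q_-\}\subset\OO$. As $\OO$ is a union of particle paths, the claim follows.

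Because $U$ is a global smooth solution, $\phi$ is now smooth near the closed layer, and so is $u$. For $s<\sigma$ we have $-\partial_qu=1/\mu$, and $\mu$ is bounded above by \eqref{mu} and \eqref{boot}. Thus $\partial_qu<0$ at $s=\sigma$ as well. The closed layer is regular, and \eqref{boot} holds on it by continuity.
\end{proof}

We now work in $\{s\ge0,\ 0\le u\le1\}\times\Sph$.

\begin{lem}\label{rad}
For $|I|\le4$ we have $Z^I\psi=O_*(\kappa)$.
\end{lem}
\begin{proof}
By \eqref{psieq} and \eqref{boot}, $\partial_u\partial_sZ^I\psi=O_*(\kappa)$ for $|I|\le4$. Integrating in $u$ from $0$ gives $\partial_sZ^I\psi=O_*(\kappa)$. So there is a function $F(u,\omega)\in C^4([0,1]\times\Sph)$, the radiation field, such that
\[Z^I(\psi-F)=O_*(\kappa),\qquad|I|\le4.\]
Both $F$ and $F_u$ vanish at $u=0$. We must show that $F=0$.

First, $0<\mu=1+GsF_{uu}+O_*(\kappa)$ for all $s$. Therefore
\begin{equation}\label{raref}
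GF_{uu}\ge0.
\end{equation}
Next we estimate the kinetic energy in the layer. There $\rho\ge\frac12$, $dx=r^2\mu\,du\,d\omega$, and
\[r\,\partial_r\phi=w_q-w/r=-F_u+O_*(\kappa).\]
It follows that
\[2\int\rho|v|^2dx\ge\int_{\Sph}\int_0^1F_u^2\,(1+GsF_{uu})\,du\,d\omega-O_*(\kappa).\]
By \eqref{kin}, the left side stays bounded as $s\to\infty$. Together with \eqref{raref}, this forces $F_u^2F_{uu}=0$ everywhere. So $F_u^3$ is independent of $u$. Hence $F_u=0$ and $F=0$.
\end{proof}

\subsection{Proof of Proposition \ref{layer}}
By Lemma \ref{rad}, $q=-u+O_*(\kappa)$ and $\mu=1+O_*(\kappa)$. So for some $t_2\ge t_0$, the set $\{t\ge t_2,\ -\frac34\le q\le0\}$ lies in $\{0\le u\le1\}$, and $\mu\ge\frac12$ there. By \eqref{inv} and \eqref{second}, $w$ and its first and second derivatives with respect to $\partial_q,\tY_k$ are $O_*(\kappa)$. Since $\phi=w/r$, on this set we have
\[|\phi|+|\partial\phi|+|\partial^2\phi|=O_*(\kappa^2),\qquad (\partial_t+\partial_r)\phi=\frac{\kappa w_s}{r}-\frac{w}{r^2}=O_*(\kappa^3).\]
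In particular, $\phi$ solves \eqref{lin} with $|V|\lesssim t^{-3/2}$.

We apply Proposition \ref{yu} in the time variable $t-t_2$, with
\[R_1=t_2,\qquad R_2=t_2-\tfrac34,\qquad\gamma=\tfrac12,\qquad\gamma'=\tfrac14.\]
The corresponding set $\mathcal D$ is contained in $\{t>t_2,\ q>-\frac34\}$, and it contains $\{q\ge-\frac12\}$ for all large $t$. So $\phi=0$ in the latter region. As $S=\bar S$ in $\OO$, we have $U=0$ there. \qed

\section{Proof of the main theorems}\label{s5}

\subsection{Proof of Theorem \ref{thm1}}
By scaling we may assume that $R=\frac18$. Suppose that $K(t_1)\subset B_R$ and $\norm{U(t_1)}_{H^{11}}\le\eps_0$ at some time $t_1$. Put $t_*=t_1+\varrho_0-R$. Then $K(t_*)\subset B_{\varrho_0}$ by \eqref{fsp}. If $\eps_0$ is small, then \eqref{tame} on $\R^3$ gives $\norm{U(t_*)}_{H^{11}}\le\varrho_0^{-12}$. By Proposition \ref{layer}, for all large $t$,
\[K(t)\subset B_{R+t-t_1-1/2}=B_{t-(t_1+3R)}.\]
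Lemma \ref{front}(i) then gives $K(t)\subset B_R$ for $t_1\le t\le t_1+3R$. We apply this successively at the times $t_1=0,3R,6R,\dots$ in $[0,T]$, and finally at $t_1=T$. \qed

\subsection{Proof of Theorem \ref{thm2}}
A silent solution vanishes in the wave zone for large $t$, so $\nabla^3U$ is bounded there. Now let $U$ be a global solution that is not silent. In this subsection constants may depend on $U$ and $j$.

By Lemma \ref{front}, $q_*$ is finite and, for large $t$,
\begin{equation}\label{pinch}
t+q_*\le R(t)\le t+q_*+M/t.
\end{equation}
Set $\W_t=\{|x|\ge t+q_*-40M/t\}$. For large $t$ this set lies in the wave zone. We claim that for $j\ge27$ and all large $t$,
\begin{equation}\label{growth2}
\norm{\nabla^jU(t)}_{L^\infty(\W_t)}\ge t^{j-27},
\end{equation}
which implies \eqref{growth}.

Suppose that \eqref{growth2} fails at a large time $t$. Put
\[\delta=4M/t,\qquad\varrho=R(t)/\delta\sim t^2,\qquad\widetilde U(t',x')=U(t+\delta t',\delta x').\]
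Then $\widetilde U$ is a global solution, and $\widetilde U(0)$ is supported in $B_\varrho$. By \eqref{pinch}, the set $\{|x'|\ge\varrho-10\}$ corresponds to a subset of $\W_t$. On this set $|\nabla^j\widetilde U(0)|\le\delta^jt^{j-27}\lesssim t^{-27}$. Integrating radially from $|x'|=\varrho$ gives the same bound for all lower derivatives. Hence, if $t$ is large enough,
\[\big\|\widetilde U(0)\big\|_{H^{11}(|x'|\ge\varrho-10)}\le C\varrho\,t^{-27}\le\varrho^{-12}.\]
Proposition \ref{layer} and \eqref{pinch} now give
\[q_*\le R(t)-t-\delta/2\le q_*-M/t.\]
This contradiction proves \eqref{growth2}.

Finally, suppose that $\nabla^3U$ is bounded in the wave zone. By \eqref{pinch}, every point of $\W_t$ is within radial distance $41M/t$ of the region where $U(t)$ vanishes. Taylor's formula gives
\[|U|\lesssim t^{-3},\qquad|\nabla U|\lesssim t^{-2}\qquad\text{on }\W_t.\]
The boundary of $\W_t$ moves with speed $1+40Mt^{-2}$, which exceeds $|v|+c=1+O(t^{-3})$ for large $t$. So \eqref{tame} applies, and the integral in it converges. Thus $\norm{U(t)}_{H^{30}(\W_t)}$ is bounded as $t\to\infty$. By Sobolev's inequality, this contradicts \eqref{growth2} with $j=28$. \qed

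\subsection{Proof of the corollaries}
In this subsection constants may depend on $R$. Let $\pi=p-\bar p$. From \eqref{euler},
\begin{equation}\label{pieq}
D_t\Big(\frac{D_t\pi}{\rho c^2}\Big)-\dv\Big(\frac{\nabla\pi}{\rho}\Big)=\partial_iv^j\,\partial_jv^i.
\end{equation}

\subsubsection{Proof of Corollary \ref{cor1}}
On $[0,3R]$ the solution is $O(\eps)$ in $C^2$. By Theorem \ref{thm1} with $T=0$, it is supported in $B_R$ during this time.

Let $y(t)=\norm{\nabla(\pi,v)(t)}_{L^2}$. Differentiate the symmetric system
\[(\rho c^2)^{-1}D_t\pi+\dv v=0,\qquad\rho D_tv+\nabla\pi=0\]
in $x$. Since $|\partial_t(\pi,v)|\lesssim|\nabla(\pi,v)|$, the commutators are $O(\eps)|\nabla(\pi,v)|$. Hence $y(t)\lesssim y(0)$ on $[0,3R]$. So \eqref{pieq} has the form
\[\Box\pi=\partial_\alpha(k^{\alpha\beta}\partial_\beta\pi)+f,\qquad k^{\alpha\beta}=k^{\beta\alpha},\qquad\norm{k}_{C^1}\lesssim\eps,\qquad\norm{f(t)}_{L^2}\lesssim\eps y(0).\]

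Set $E(t)=\frac12\norm{\partial\pi(t)}_{L^2}^2$, $\mathcal E=\max_{[0,3R]}E$ and $\mathcal R=\eps(\mathcal E+y(0)\mathcal E^{1/2})$. We multiply the equation by $\pi_t$ and by $x\cdot\nabla\pi+\pi$, and integrate by parts. This gives, respectively,
\[E(t)=\mathcal E+O(\mathcal R),\qquad\int_0^{3R}E\,dt=-\Big[\int\pi_t\,(x\cdot\nabla\pi+\pi)\,dx\Big]_{t=0}^{t=3R}+O(\mathcal R).\]
Since $\norm{x\cdot\nabla\pi+\pi}_{L^2}^2=\norm{x\cdot\nabla\pi}_{L^2}^2-2\norm{\pi}_{L^2}^2$, the bracket is at most $2R\mathcal E$ in absolute value. Thus $3R\mathcal E\le2R\mathcal E+O(\mathcal R)$. For small $\eps$ we get $\mathcal E^{1/2}\lesssim\eps y(0)$.

At $t=0$ it follows that
\[\norm{\nabla\pi}_{L^2}+\norm{\dv v}_{L^2}\lesssim\mathcal E^{1/2}\lesssim\eps\big(\norm{\nabla\pi}_{L^2}+\norm{\dv v}_{L^2}+\norm{\curl v}_{L^2}\big).\]
Absorbing the first two terms and using Poincar\'e's inequality, we obtain \eqref{incomp}. \qed

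\subsubsection{Proof of Corollary \ref{cor2}}
Let $\supp U_1\subset B_R$, and suppose that the solution is global for a sequence $\eps\to0$. Dividing \eqref{incomp} by $\eps$ and passing to the limit gives $p_1=0$ and $\dv v_1=0$. So $U_1$ is a steady solution of the linearized equations. By the standard energy estimates, $U=\eps U_1+O(\eps^2)$ in $C^3([0,3R]\times\R^3)$.

Along a subsequence, $\eps^{-2}\pi$ converges in $C^2$ to a function $\pi_2$. By Theorem \ref{thm1}, $\pi_2(t)$ is supported in $B_R$ for $0\le t\le3R$. At $t=0$ we have $\pi=\pi_t=0$, so \eqref{pieq} gives
\[\partial_t^2\pi_2-\Delta\pi_2=g:=\partial_i\partial_j(v_1^iv_1^j),\qquad(\pi_2,\partial_t\pi_2)|_{t=0}=0.\]
Thus $\partial_t\pi_2$ is a free wave with data $(0,g)$ supported in $B_R$. By Huygens' principle it vanishes in $B_R$ for $t>2R$. It therefore vanishes everywhere for $2R<t\le3R$, and conservation of energy gives $g=0$. But $\int|x|^2g\,dx=2\int|v_1|^2dx$. Hence $v_1=0$, contrary to the assumption $(p_1,v_1)\not\equiv0$. \qed

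\end{document}
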